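\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\D{\mathbb{D}}
\def\G{\Gamma}
\newcommand{\Hs}{\mathcal{H}^s}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tang}{Tan}
\numberwithin{equation}{section}

\title{Identifying H\"older rectifiable measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 28A75; Secondary 26A16, 28A80, 30L99}
\keywords{H\"older curves, rectifiable measures, identification problem, parameterization, tangents}

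\begin{document}

\begin{abstract}
For every $s>1$ we characterize the measures that are carried by $(1/s)$-H\"older curves. The characterization is pointwise and requires no doubling, density, or absolute continuity hypothesis. It uses a Jones-type function in which flatness is replaced by the size of the gaps that cut a point off from the mass around it. This solves the identification problem of Badger and Vellis for curves, and the result extends to every complete separable metric space. We also show that a pointwise doubling measure on $\R^N$ with positive lower $s$-density and connected tangents is carried by $(1/s)$-H\"older curves. However, no condition on the family of tangents is both necessary and sufficient: there are two Ahlfors $s$-regular sets with the same typical tangents, one contained in a $(1/s)$-H\"older curve and the other meeting every such curve in a null set.
\end{abstract}

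\maketitle

\section{Introduction}

Besicovitch's theory of sets of finite length \cite{Bes} shows that a global property, being covered by countably many Lipschitz curves, can be tested one point at a time, by means of tangent lines or densities. A third test comes from the beta numbers of Jones \cite{Jones}: such a set is rectifiable exactly when $\int_0^1\beta_2(x,r)^2\,dr/r$ is finite almost everywhere \cite{Tolsa,AT}. Badger and Schul \cite{BS} found a test of this kind for arbitrary Radon measures on $\R^N$; see \cite{BLZ} for Carnot groups.

In dimensions $s>1$, Mart\'in and Mattila \cite{MM93,MM00} proposed a theory in which Lipschitz curves are replaced by \emph{$(1/s)$-H\"older curves}, that is, images of $(1/s)$-H\"older maps on $[0,1]$. Every Radon measure is uniquely the sum of a measure \emph{carried by} countably many such curves and a measure that vanishes on all of them. The \emph{identification problem} of Badger and Vellis \cite{BV1} (see also \cite{Badger}) asks for a geometric description of these two parts. It was open even for the Hausdorff measure $\Hs$ on a set of finite measure.

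The earlier results are one-sided. Positive lower $s$-density is necessary but not sufficient \cite{MM93,BV1}. It is sufficient that the density ratios tend to infinity quickly \cite{BV1}, or that the measure be concentrated in thin tubes in a suitable sense \cite{BNV}, but both conditions fail for the Sierpi\'nski carpet, which is a H\"older curve by a theorem of Remes \cite{Remes}. For sets, there are sufficient conditions in terms of covering numbers \cite{BV1,BZ,BMNS}, and Balka and Keleti \cite{BK} gave a global characterization in terms of optimal orderings of finite subsets. Shaw and Vellis \cite{SV} approached the subject through tangents, and found H\"older curves with infinitely many topologically distinct tangents at almost every point. Their examples suggest that there is no useful list of model sets to take the place of lines.

Our solution of the identification problem uses no model sets. Throughout, $s>1$, $X$ is a complete separable metric space, $\mu$ is a locally finite Borel measure on $X$, and $B(x,r)$ is an open ball.

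\begin{definition}\label{def:gap}
Let $c>0$. A point $y\in X$ is \emph{$\delta$-heavy} if $\mu(B(y,\delta))>c\delta^s$. A \emph{heavy $\delta$-chain} is a finite sequence of $\delta$-heavy points in which consecutive points are at distance less than $\delta$. The \emph{cluster} $C_c(x,r,\delta)$ is the union of the balls $B(y,\delta)$ over all $y$ that are joined to $x$ by a heavy $\delta$-chain in $B(x,r)$. It is empty if $x$ is not $\delta$-heavy. The \emph{gap number} of $\mu$ at $x$ and scale $r$ is
\[
g_c(x,r):=\sup\left\{\frac{\delta}{r}\ :\ 0<\delta\le r,\ \ \mu(C_c(x,r,\delta))\le cr^s\right\}\in[0,1],
\]
where $\sup\emptyset=0$, and we set
\[
J_c(x):=\int_0^1 g_c(x,r)^s\,\frac{dr}{r}.
\]
\end{definition}

In words, we look at $\mu$ with resolution $\delta$, and ask how much mass can be reached from $x$ inside $B(x,r)$ without crossing a gap. The gap number is the coarsest relative resolution at which too little mass can be reached. Like a beta number, it is local: it depends only on the restriction of $\mu$ to $B(x,2r)$.

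Since $X$ may contain no curves, we work with \emph{$(1/s)$-H\"older fragments}, that is, $(1/s)$-H\"older images of compact subsets of $\R$. In $\R^N$, or in any Banach space, linear interpolation extends each fragment to a $(1/s)$-H\"older curve, so there the word ``fragment'' may be replaced by ``curve''.

\begin{theorem}\label{thm:main}
The set
\[
\mathcal{R}:=\{x\in X: J_c(x)<\infty\text{ for some }c>0\}
\]
is Borel and is covered by countably many $(1/s)$-H\"older fragments. Moreover, $\mu(\G\setminus\mathcal{R})=0$ for every $(1/s)$-H\"older fragment $\G$.

In particular, a Radon measure $\mu$ on $\R^N$ is carried by $(1/s)$-H\"older curves if and only if for $\mu$-a.e.\ $x$ there exists $c>0$ such that $\int_0^1 g_c(x,r)^s\,dr/r<\infty$.
\end{theorem}

For example, let $\mu$ be the Hausdorff measure on an $s$-dimensional self-similar set with the open set condition. If the set is connected, then $g_c$ vanishes on it for small $c$ and $r\le 1$. If its pieces are disjoint, then each $g_c$ is bounded below. This agrees with the theorems of Remes \cite{Remes} and of Mart\'in and Mattila \cite{MM93}.

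The harder half of Theorem \ref{thm:main} follows from a quantitative parameterization theorem. Define the \emph{H\"older length} $\ell_s(F)$ of a set $F$ to be the infimum of all $L>0$ for which there are a set $D\subset[0,L]$ and a surjection $f:D\to F$ with
\begin{equation}\label{eq:holder}
d(f(t),f(u))^s\le|t-u|\qquad\text{for all }t,u\in D.
\end{equation}

\begin{theorem}\label{thm:quant}
Let $F\subset X$ have diameter at most $R$, and let $U=\bigcup_{x\in F}B(x,2R)$. Suppose that for every $x\in F$,
\[
\mu(B(x,r))\ge cr^s\quad\text{for }0<r\le R,\qquad\text{and}\qquad\int_0^R g_c(x,r)^s\,\frac{dr}{r}\le M.
\]
Then $\ell_s(F)\le C(1+M)\mu(U)/c$, where $C$ depends only on $s$.
\end{theorem}

Proposition \ref{prop:nec} is a quantitative converse. We do not address the identification problem for H\"older images of cubes of dimension two or more.

\subsection{Tangents and densities}

The same methods show what tangents can and cannot say about H\"older rectifiability. However exotic the tangents may be, it suffices that they are connected. The definitions are recalled in \textsection\ref{sec:tan}.

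\begin{theorem}\label{thm:conn}
Let $\mu$ be a Radon measure on $\R^N$. Let $E$ be the set of points $x$ such that
\[
\liminf_{r\to0}\frac{\mu(B(x,r))}{r^s}>0,\qquad\limsup_{r\to0}\frac{\mu(B(x,2r))}{\mu(B(x,r))}<\infty,
\]
and every tangent measure of $\mu$ at $x$ has connected support. Then $E$ is covered by countably many $(1/s)$-H\"older curves.
\end{theorem}

For Lipschitz curves, results of this type are due to Azzam and Mourgoglou \cite{AM} and to Bate and Valentine \cite{BateV}. As a consequence we obtain a density criterion. It has content only when the constant on the right is less than $1$, and at $s=1$ that constant is Besicovitch's $3/4$. Here $\Hs$ is defined by sums of $s$-th powers of diameters.

\begin{corollary}\label{cor:bes}
Let $E\subset\R^N$ be a Borel set with $\Hs(E)<\infty$. If
\[
\liminf_{r\to0}\frac{\Hs(E\cap B(x,r))}{(2r)^s}>\frac12\left(\frac32\right)^s\qquad\text{for $\Hs$-a.e.\ }x\in E,
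\]
then countably many $(1/s)$-H\"older curves cover $\Hs$-almost all of $E$.
\end{corollary}

Once tangents are allowed to have two components, they no longer decide the question.

\begin{theorem}\label{thm:ex}
For each $s>1$ there are compact Ahlfors $s$-regular sets $E_1,E_2$ in a Euclidean space, and a family $\mathcal{T}$ of closed sets with at most two components each, such that
\begin{enumerate}
\item $\tang(E_i,x)=\mathcal{T}$ for $\Hs$-a.e.\ $x\in E_i$ and $i=1,2$;
\item $E_1$ is contained in a $(1/s)$-H\"older curve;
\item $\Hs(E_2\cap\G)=0$ for every $(1/s)$-H\"older curve $\G$.
\end{enumerate}
Moreover, $E_1$ and $E_2$ support Ahlfors $s$-regular measures that have the same family of tangent measures almost everywhere.
\end{theorem}

Thus Besicovitch's characterization by tangents has no analogue for $s>1$. A characterization has to involve a rate, as Theorem \ref{thm:main} does.

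\subsection{Outline of the proofs}

In Section \ref{sec:nec} we bound $J_c$ on a H\"older fragment, by lifting the measure to the parameter interval and stopping at intervals of low density.

Sections \ref{sec:tree}--\ref{sec:proof} prove Theorem \ref{thm:quant}. By compactness, it is enough to bound the H\"older length of a finite set $A\subset F$. In Section \ref{sec:tree} we parameterize any tree that has enough mass hanging from each of its arcs. The idea of slowing a tour down by excursions into side branches goes back to Remes \cite{Remes} and is used in \cite{BV2,SV}. Without self-similarity, the side branches may be far too large for this purpose, so we visit a large branch in two separate trips and traverse each arc up to six times. In Section \ref{sec:finite} we build such a tree through $A$, working from small scales to large ones. The cost of its edges is controlled by the gaps of $A$ itself.

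The set $A$ may have many more gaps than $\mu$ does, because heavy chains can leave $A$. A chain that leaves $A$ passes through a heavy ball whose radius is comparable to its distance from $A$. As in \cite{AM}, the mass of such balls pays for additional edges. This is carried out in Sections \ref{sec:marks} and \ref{sec:proof}.

We prove Theorem \ref{thm:conn} and Corollary \ref{cor:bes} in Section \ref{sec:conn}. The sets of Theorem \ref{thm:ex} are built in Section \ref{sec:ex} from a snowflake curve that splits into two parallel copies at a sparse sequence of scales. The tangents do not see how sparse the sequence is, but $J_c$ does.

\section{Preliminaries}\label{sec:prelim}

We write $\D=\{1,\frac12,\frac14,\dots\}$ and denote closed balls by $\overline{B}(x,r)$. The notation $a\lesssim b$ means that $a\le Cb$ with $C$ depending only on $s$.

\subsection{H\"older length}

A map satisfying \eqref{eq:holder} extends to $\overline{D}$. Hence a subset of $X$ has finite H\"older length if and only if it lies in a $(1/s)$-H\"older fragment. The following compactness fact is essentially \cite[Lemma 3.1]{BK}.

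\begin{lemma}\label{lem:finite}
For every $F\subset X$, $\ell_s(F)=\sup\{\ell_s(A):A\subset F\text{ finite}\}$.
\end{lemma}

\begin{proof}
Let $L<\infty$ be larger than the supremum. An $\varepsilon$-separated subset of $F$ has at most $1+L\varepsilon^{-s}$ points, so $\overline{F}$ is compact. Let $(x_i)$ be dense in $F$. For each $n$ there are $t_{n,1},\dots,t_{n,n}\in[0,L]$ with $d(x_i,x_j)^s\le|t_{n,i}-t_{n,j}|$. Along a subsequence, $t_{n,i}\to t_i$ for every $i$. The map $t_i\mapsto x_i$ is well defined and satisfies \eqref{eq:holder}. Its extension to the closure of $\{t_i\}$ has a compact image, which contains $F$. Thus $\ell_s(F)\le L$. The other inequality is clear.
\end{proof}

\subsection{Gap numbers}

Gap numbers are unchanged if we multiply $d$ and $r$ by $a$, multiply $\mu$ by $b$, and multiply $c$ by $ba^{-s}$. We will need three more properties.

\begin{lemma}\label{lem:gap}
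\begin{enumerate}
\item If $c'\le c$, then $g_{c'}\le g_c$.
\item The function $g_c$ is upper semicontinuous. Consequently $J_c$ and $\mathcal{R}$ are Borel.
\item If $J_c(x)<\infty$, then $\mu(B(x,r))>c(r/2)^s$ for all small $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decreasing $c$ enlarges the clusters and lowers the threshold, which gives (1).

Suppose that $\mu(C_c(x,r,\delta))>a\ge0$. By separability, this inequality is witnessed by finitely many chains. All the conditions involved are open, so these chains, preceded by $x'$, also witness it for all $(x',r',\delta')$ near $(x,r,\delta)$. Therefore the set of triples with $\delta\le r$ and $\mu(C_c(x,r,\delta))\le cr^s$ is closed in $X\times(0,\infty)^2$. It follows that $\{g_c\ge t\}$ is closed for each $t>0$. By (1), rational values of $c$ suffice in the definition of $\mathcal{R}$. This proves (2).

If $\mu(B(x,r))\le c(r/2)^s$, then for $t\in[r/2,r]$ the point $x$ is not $t$-heavy, so $g_c(x,t)=1$. When $J_c(x)<\infty$, this cannot happen for arbitrarily small $r$.
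\end{proof}

\subsection{Chains in finite sets}

Let $A$ be a finite metric space and $\delta\ge0$. A \emph{$\delta$-chain} is a finite sequence in $A$ with consecutive distances at most $\delta$. Let $\rho_\delta(x,y)$ be the least diameter of a $\delta$-chain from $x$ to $y$, or $\infty$ if there is none. This is a metric with values in $[0,\infty]$. We have $\rho_\delta(x,y)\ge d(x,y)$, with equality when $d(x,y)\le\delta$. Set
\[
K_\delta(x,r):=\{y\in A:\rho_\delta(x,y)\le r\}.
\]
Each point of $K_\delta(x,r)$ is joined to $x$ by a $\delta$-chain inside $K_\delta(x,r)$. If $r\le\delta$, then $K_\delta(x,r)=A\cap\overline{B}(x,r)$. The \emph{$\delta$-component} of $x$ is the set of $y$ with $\rho_\delta(x,y)<\infty$.

\subsection{Tangents}\label{sec:tan}

Let $E\subset\R^N$ be closed and $x\in E$. As in \cite{SV}, $\tang(E,x)$ is the family of Attouch--Wets limits of sets $r_i^{-1}(E-x)$ with $r_i\to0$. Here closed sets $E_i$ converge to a closed set $T$ if, for all $R,\varepsilon>0$ and all large $i$, the part of each of $E_i,T$ in $\overline{B}(0,R)$ lies within distance $\varepsilon$ of the other set. A \emph{tangent measure} \cite{Preiss} of a Radon measure $\mu$ at $x$ is a nonzero Radon measure that is a weak limit of $a_i\mu_{x,r_i}$, where $a_i>0$, $r_i\to0$, and $\mu_{x,r}(S)=\mu(x+rS)$. Both families are invariant under dilations.

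\section{Gap numbers on H\"older curves}\label{sec:nec}

In this section we prove the necessary half of Theorem \ref{thm:main} in the following form.

\begin{proposition}\label{prop:nec}
Let $D\subset[0,L)$ be compact, let $f:D\to X$ satisfy \eqref{eq:holder}, and let $\G=f(D)$. For each $c>0$ there is a Borel set $\G_c\subset\G$ such that
\[
\mu(\G\setminus\G_c)\le8cL\qquad\text{and}\qquad\int_{\G_c}\int_0^{L^{1/s}}g_c(x,r)^s\,\frac{dr}{r}\,d\mu(x)\le32cL.
\]
\end{proposition}

\begin{proof}
The function $\sigma(x)=\min f^{-1}(x)$ is Borel on $\G$, because its sublevel sets are compact. Let $\nu$ be the image under $\sigma$ of the finite measure $\mu|_\G$. Consider the half-open dyadic subintervals of $[0,L)$, and let $I_1,I_2,\dots$ be the maximal ones with $\nu(I)\le8c|I|$. Set $\G_c=\G\setminus\sigma^{-1}(\bigcup_iI_i)$. Then $\mu(\G\setminus\G_c)\le8cL$.

Let $h$ range over $\{L,L/2,L/4,\dots\}$, and put $U_h=[0,L)\setminus\bigcup_{|I_i|\ge h}I_i$. This set is a union of dyadic intervals $I$ of length $h$, each with $\nu(I)>8ch$. It has at most $1+\card\{i:|I_i|\ge h\}$ components. For $x\in\G_c$, let $U_h(x)$ be the component that contains $\sigma(x)$. Then
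\begin{equation}\label{eq:comp}
\int_{\G_c}\sum_h\frac{h}{\nu(U_h(x))}\,d\mu(x)\le\sum_hh\left(1+\card\{i:|I_i|\ge h\}\right)\le4L.
\end{equation}

Fix $x\in\G_c$ and $0<\delta\le r\le L^{1/s}$, and choose $h$ with $\delta^s/8<h\le\delta^s/4$. We claim that
\begin{equation}\label{eq:claim}
\mu(C_c(x,r,\delta))\le cr^s\quad\text{implies}\quad\nu(U_h(x))\le cr^s.
\end{equation}
Let $V$ be the union of the dyadic intervals $I$ of length $h$ that lie in $U_h(x)\cap(\sigma(x)-r^s,\sigma(x)+r^s)$. It is an interval containing $\sigma(x)$. For each of these $I$ pick $y_I\in\sigma^{-1}(I)$, with $y_I=x$ if $\sigma(x)\in I$. By \eqref{eq:holder} we have $\sigma^{-1}(I)\subset B(y_I,\delta)$. Since $\nu(I)>8ch>c\delta^s$, the point $y_I$ is $\delta$-heavy. By \eqref{eq:holder} again, the points $y_I$, taken in order, form a heavy $\delta$-chain in $B(x,r)$. Hence $\mu(C_c(x,r,\delta))\ge\nu(V)$. If $V\ne U_h(x)$, then $|V|\ge r^s-h\ge r^s/2$, and so $\nu(V)>cr^s$. This proves \eqref{eq:claim}.

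It follows that
\[
g_c(x,r)^s\le\sum_{h:\ \nu(U_h(x))\le cr^s}\frac{8h}{r^s},\qquad\text{and so}\qquad\int_0^{L^{1/s}}g_c(x,r)^s\,\frac{dr}{r}\le\frac{8c}{s}\sum_h\frac{h}{\nu(U_h(x))}.
\]
We conclude by \eqref{eq:comp}.
\end{proof}

\section{H\"older parameterizations of trees}\label{sec:tree}

A \emph{finite metric tree} $T$ is a finite combinatorial tree whose edges are intervals of positive length. We write $|S|$ for the total length of $S\subset T$, and $[a,b]$, $(a,b)$ for the closed and open arcs between $a,b\in T$. Let $T(a,b)$ be the component of $T\setminus\{a,b\}$ that contains $(a,b)$. A \emph{walk} is a unit speed path $\gamma$ in $T$, and $|\gamma|$ is its duration.

\begin{proposition}\label{prop:tree}
Let $\phi$ be a continuous map from a finite metric tree $T$ to a metric space, such that
\begin{equation}\label{eq:hang}
d(\phi(a),\phi(b))^s\le|T(a,b)|\qquad\text{for all distinct }a,b\in T.
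\end{equation}
Then $\ell_s(\phi(T))\lesssim|T|$.
\end{proposition}

Fix $T$ and $\phi$ as above, and write $d_\phi(a,b)=d(\phi(a),\phi(b))$. We begin with a consequence of a coloring theorem of Asinowski et al.\ \cite{Asi}, and include their argument.

\begin{lemma}\label{lem:color}
Given $m_1,\dots,m_l>0$, the indices can be colored with six colors so that for each color $i$, each set $I$ of consecutive indices, and each $t>0$,
\[
\sum_{j\in I\text{ of color }i}\min\{m_j,t\}\ge\frac1{16}\sum_{j\in I}\min\{m_j,t\}-t.
\]
\end{lemma}

\begin{proof}
Insert the indices one at a time, in order of decreasing $m_j$, into a list that is kept in the natural order. We maintain a partial coloring such that (a) no color occurs twice among $6$ consecutive entries, and (b) every color occurs among any $16$ consecutive entries. Inserting an uncolored entry preserves (a). Suppose that afterwards some $16$ consecutive entries miss the color $i$. By (a), at most five of the middle six are colored, and giving the color $i$ to an uncolored one of these six preserves (a). We repeat this until (b) holds. At the end, color the remaining indices arbitrarily.

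For each $u\ge0$, the set $\{j\in I:m_j>u\}$ consists of consecutive entries of the list at some stage. If it has $n$ elements, then by (b) at least $n/16-1$ of them have color $i$. Now integrate over $u\in(0,t)$.
\end{proof}

\subsection{Branches}

We define rooted subtrees $w$ of $T$, called \emph{branches}, with roots $o_w$. The first branch is $T$, rooted at any vertex. Given a branch $w$, let
\[
h(w)=\max_{z\in w}d_\phi(o_w,z).
\]
Choose a \emph{spine} $P_w$, which is an arc from $o_w$ to a leaf of $w$ other than $o_w$, passing through a point where this maximum is attained. The closures of the components of $w\setminus P_w$ are the \emph{children} of $w$. They are again branches, each rooted at the point where it meets $P_w$. A child has fewer edges than its parent, so the process ends. If $a,b\in P_w$, then $T(a,b)$ is the union of $(a,b)$ and the children of $w$ rooted in $(a,b)$.

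Orient $P_w$ away from $o_w$, and for $p\in P_w$ set
\[
H_w(p)=\max_{q\in[o_w,p]}d_\phi(o_w,q).
\]
This function increases continuously from $0$ to $h(w)$. Define $r(T)=h(T)$, and $r(v)=\frac12H_w(o_v)$ if $v$ is a child of $w$. A branch $w$ is \emph{short} if $h(w)\le r(w)$ and \emph{long} otherwise. If $w$ is long, let $p_w$ be the first point of $P_w$ with $d_\phi(o_w,p_w)=r(w)$.

Order the children $v$ of $w$ by the position of their roots on $P_w$, breaking ties arbitrarily. Color them with $1,\dots,6$ by applying Lemma \ref{lem:color} to the numbers $|v|$.

\subsection{The walks}

We define a closed walk $\alpha(w)$ based at $o_w$ for every branch $w$, and a second closed walk $\beta(w)$ based at $o_w$ for every long branch. Assume that this has been done for the children of $w$.

The branch $w$ has six \emph{passes}. The $i$-th pass runs along the spine, away from $o_w$ if $i$ is odd and towards $o_w$ if $i$ is even. It runs over all of $P_w$, except that for a long branch the fifth and sixth passes run only over $[o_w,p_w]$. Whenever the $i$-th pass meets the root of a child $v$ of color $i$, it performs $\alpha(v)$ and then continues. The second pass also performs, at the appropriate roots, all the walks of children that are left over. These are the walks $\beta(v)$, and the walks $\alpha(v)$ of color $5$ or $6$ whose roots are not met by the last two passes.

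If $w$ is short, then $\alpha(w)$ is the concatenation of passes $1$ to $6$. If $w$ is long, then $\beta(w)$ is the concatenation of passes $1$ to $4$, and $\alpha(w)$ is the concatenation of passes $5$ and $6$.

Each walk of each child is used exactly once. By induction, the one or two walks of $w$ together cover $w$ and have total duration at most $6|w|$. Furthermore,
\begin{equation}\label{eq:size}
d_\phi(o_w,z)\le2r(w)\qquad\text{for every point $z$ of }\alpha(w).
\end{equation}
This is clear if $w$ is short. If $w$ is long, it follows by induction, since the children $v$ rooted in $[o_w,p_w]$ have $r(v)\le r(w)/2$.

Fix an integer $n\ge16(8^s+1)$ depending only on $s$, and set $\kappa=(4/n)^s$. The next lemma says that every pass is slow.

\begin{lemma}\label{lem:slow}
For every branch $w$, every color $i$, and all $a,b\in P_w$,
\begin{equation}\label{eq:slow}
|(a,b)|+\sum_v|\alpha(v)|\ge\kappa\,d_\phi(a,b)^s,
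\end{equation}
where the sum is over the children of $w$ of color $i$ rooted in $(a,b)$. Moreover,
\begin{equation}\label{eq:duration}
|\alpha(w)|\ge\min\{|w|,\kappa\,r(w)^s\}.
\end{equation}
\end{lemma}

\begin{proof}
Assume \eqref{eq:duration} for the children of $w$. We may suppose that $a$ precedes $b$ and that $\Delta:=d_\phi(a,b)>0$. Since $H_w(b)\ge\Delta/2$, there is a first point $a_0\in[a,b]$ with $H_w(a_0)\ge\Delta/4$. Either $a_0=a$ or $H_w(a_0)=\Delta/4$. In both cases $d_\phi(a,a_0)\le\Delta/2$, so $d_\phi(a_0,b)\ge\Delta/2$.

Put $t=(\Delta/2n)^s$. Each child $v$ rooted in $(a_0,b)$ has $r(v)\ge\Delta/8$, hence $\kappa r(v)^s\ge t$, and hence $|\alpha(v)|\ge\min\{|v|,t\}$.

For $1\le j\le n$, let $a_j$ be the first point of $[a_0,b]$ with $d_\phi(a_0,a_j)=j\Delta/2n$. By \eqref{eq:hang}, the length of $(a_{j-1},a_j)$ plus the lengths of the children rooted in it is at least $t$. This remains true if the length of each child is truncated at $t$. Summing over $j$, we get
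\[
|(a_0,b)|+\sum_{o_v\in(a_0,b)}\min\{|v|,t\}\ge nt.
\]
By Lemma \ref{lem:color}, the left side of \eqref{eq:slow} is therefore at least $(n/16-1)t\ge8^st=\kappa\Delta^s$.

If $w$ is short, then $\alpha(w)$ covers $w$, so $|\alpha(w)|\ge|w|$. If $w$ is long, then \eqref{eq:slow} with $i=5$ and $[a,b]=[o_w,p_w]$ gives $|\alpha(w)|\ge\kappa r(w)^s$.
\end{proof}

\begin{lemma}\label{lem:ends}
Let $\gamma:[0,|\gamma|]\to T$ be $\alpha(w)$ or $\beta(w)$. Then for every $t$,
\[
d_\phi(o_w,\gamma(t))\le2\kappa^{-1/s}\min\{t,|\gamma|-t\}^{1/s}.
\]
\end{lemma}

\begin{proof}
Let $p$ be the last point of $P_w$ that $\gamma$ has reached by time $t$. Applying \eqref{eq:slow} to the opening pass of $\gamma$, we get $t\ge\kappa H_w(p)^s$. We claim that $d_\phi(o_w,\gamma(t))\le2H_w(p)$. During the opening pass, $\gamma(t)$ is either $p$ or a point of a walk $\alpha(v)$ with $o_v=p$, and the claim follows from \eqref{eq:size} for $v$. After the opening pass, either $H_w(p)=h(w)$, or else $\gamma=\alpha(w)$ and $H_w(p)=r(w)$. The claim is then clear or follows from \eqref{eq:size} for $w$. This gives the bound in terms of $t$. The closing pass of $\gamma$ is not the second pass, so the same argument applies with time reversed.
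\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tree}]
We show by induction that each walk $\gamma$ of each branch $w$ satisfies
\[
d_\phi(\gamma(t),\gamma(u))\le10\kappa^{-1/s}(u-t)^{1/s}\qquad\text{for }t<u.
\]
If $t$ and $u$ belong to the same walk of a child, this is the induction hypothesis. Suppose that they do not. If $t$ falls strictly inside a walk of a child, let $t'$ be the time when that walk ends, and otherwise let $t'=t$. Define $u'$ similarly, using the time when the walk begins. Then $t\le t'\le u'\le u$. By Lemma \ref{lem:ends}, the displacement on each of $[t,t']$ and $[u',u]$ is at most $2\kappa^{-1/s}(u-t)^{1/s}$. The interval $[t',u']$ splits into at most six intervals, on each of which a single pass runs between two points of $P_w$. By \eqref{eq:slow}, the displacement on each of these is at most $\kappa^{-1/s}(u-t)^{1/s}$. This completes the induction.

The branch $T$ is short, so $\alpha(T)$ covers $T$ and has duration at most $6|T|$. Rescaling the parameter of $\phi\circ\alpha(T)$ gives $\ell_s(\phi(T))\le6\cdot10^s\kappa^{-1}|T|$.
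\end{proof}

\section{Trees through finite sets}\label{sec:finite}

Our next goal is to bound the H\"older length of a finite set by its own gaps.

\begin{proposition}\label{prop:finite}
Let $A$ be a finite metric space of diameter at most $1$, and let $m$ be a finite measure on $A$. For each $x\in A$ and $r\in\D$, let $\delta(x,r)\in[0,r]$ satisfy
\[
m\left(K_{\delta(x,r)}(x,r)\right)\ge r^s.
\]
Then
\[
\ell_s(A)\lesssim m(A)+\sum_{r\in\D}\int_A\left(\frac{\delta(x,r)}{r}\right)^sdm(x).
\]
\end{proposition}

We will need to replace a cover by connected sets with a partition into connected sets. In general this forces the diameters to grow; see \cite{Drexler} for the corresponding problem in clustering. The next lemma shows that the loss is at most a small power of the number of vertices in a set of the cover.

\begin{lemma}\label{lem:cluster}
Let $k\ge3$ and $p\ge1$ be integers. Let $V$ be the vertex set of a finite graph, equipped with a metric and a measure. Suppose that every vertex has mass at least $k^{-p}$ and lies in a connected set of diameter at most $1$ and mass at least $1$. Then $V$ has a partition into connected sets of diameter at most $k7^p$ and mass at least $1$.
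\end{lemma}

\begin{proof}
Choose a maximal disjoint family of connected sets of diameter at most $7^p$ and mass at least $1$. Call them \emph{cores}, and let $Z_0$ be their union. By maximality, every vertex is joined to $Z_0$ by a path of diameter at most $1$. We construct sets $Z_0\subset Z_1\subset\dots\subset Z_p$ such that
\begin{equation}\label{eq:light}
\text{every connected subset of $V\setminus Z_i$ of diameter at most $7^{p-i}$ has mass less than $k^{-i}$.}
\end{equation}
At the same time we assign each vertex of $Z_i$ to a core, so that the vertices assigned to each core form a connected set. Property \eqref{eq:light} holds for $i=0$, and for $i=p$ it forces $Z_p=V$.

Suppose that $Z_i$ has been constructed for some $i<p$, and write $\Delta=7^{p-i-1}$. Let $\mathcal{S}$ be a maximal disjoint family of connected subsets of $V\setminus Z_i$ of diameter at most $\Delta$ and mass at least $k^{-i-1}$. For $S\in\mathcal{S}$, take a path of diameter at most $1$ from $S$ to $Z_i$, and stop it at its first vertex $z_S$ in $Z_i$. Let $S^+$ consist of $S$ and the vertices of this path other than $z_S$. Then $S^+$ is connected and $\diam(S^+\cup\{z_S\})\le2\Delta$. Set $Z_{i+1}=Z_i\cup\bigcup_SS^+$. The maximality of $\mathcal{S}$ gives \eqref{eq:light} for $i+1$.

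No set $S^+$ meets $k-1$ of the others. Otherwise the union of these $k$ sets would be a connected subset of $V\setminus Z_i$ of diameter at most $6\Delta$ and mass at least $k^{-i}$, contrary to \eqref{eq:light}. Hence we can divide the sets $S^+$ into $k$ classes, each consisting of disjoint sets. We treat the classes one after another. For $S^+$ in the current class, each component of its unassigned part is adjacent to a vertex of $S^+\cup\{z_S\}$ that was assigned before this class. Assign the component to the core of that vertex. Connectedness is preserved, and each class increases the largest distance from a vertex to its core by at most $2\Delta$.

In the end, every vertex is within $2k(7^{p-1}+\dots+1)\le k7^p/3$ of its core. The resulting sets have diameter at most $7^p+2k7^p/3\le k7^p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Fix integers $k\ge8^s$ and $p$, depending only on $s$, with $6k7^p\le8^p$. Let $\lambda=8^p$ and $r_j=\lambda^{-j}$. Note that $\lambda^s\le k^p$. The \emph{cost} of an edge $\{x,y\}\subset A$ is $d(x,y)^s$.

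\emph{Step 1: nested partitions.} For $j\ge0$ we construct a partition $\Q_j$ of $A$ such that
\begin{equation}\label{eq:cells}
m(Q)\ge r_j^s\qquad\text{and}\qquad\diam Q\le\lambda r_j\qquad\text{for all }Q\in\Q_j,
\end{equation}
together with a spanning tree of each cell $Q$. Each cell of $\Q_j$ will be a union of cells of $\Q_{j+1}$, and its tree will contain their trees. When $r_j$ is less than the smallest distance in $A$, the hypothesis gives $m(\{x\})\ge r_j^s$, and we let $\Q_j$ consist of the singletons.

Suppose that $\Q_{j+1}$ has been constructed, and write $r=r_j$. Its cells have diameter at most $r$ and mass at least $k^{-p}r^s$. For each $Q\in\Q_{j+1}$, let $x_Q\in Q$ minimize $\delta(\cdot,r)$ on $Q$, and let $\delta_Q$ be the minimum. The cells that meet $K_{\delta_Q}(x_Q,r)$ have total mass at least $r^s$. Starting from $Q$, we can collect them one at a time, joining each new cell to an earlier one by an edge of length at most $\delta_Q$. Stop as soon as the collected cells have mass at least $r^s$. This uses fewer than $k^p$ edges, and every collected cell $Q'$ satisfies $d(x_Q,x_{Q'})\le2r$. The edges used for all $Q\in\Q_{j+1}$ have total cost at most
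\begin{equation}\label{eq:cost}
k^p\sum_Q\delta_Q^s\le k^{2p}\sum_Qm(Q)\left(\frac{\delta_Q}{r}\right)^s\le k^{2p}\int_A\left(\frac{\delta(x,r)}{r}\right)^sdm(x).
\end{equation}

These edges define a graph on $\Q_{j+1}$. Apply Lemma \ref{lem:cluster} to it, with the metric $d(x_Q,x_{Q'})/4r$ and the masses $m(Q)/r^s$. Let $\Q_j$ consist of the unions of the resulting groups of cells. They have mass at least $r^s$ and diameter at most $4k7^pr+2r\le\lambda r$. Within each group, use some of the edges above to join the trees of its cells into one tree.

The partition $\Q_0$ has at most $m(A)$ cells, and we join their trees by fewer than $m(A)$ further edges. We obtain a spanning tree of $A$ in which every cell spans a subtree. By \eqref{eq:cost}, its cost is bounded by a constant times the right side of the asserted estimate.

\emph{Step 2: verification of \eqref{eq:hang}.} Give each edge a length equal to its cost, and attach to each $x\in A$ a pendant edge of length $m(\{x\})$. Call this metric tree $T$. Embed $A$ isometrically in a normed space. Define $\phi$ on $T$ to be the identity on $A$, affine on the edges of the spanning tree, and constant on the pendant edges. We claim that
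\begin{equation}\label{eq:hang2}
|T(a,b)|\ge\left(\frac{\Delta}{4\lambda^2}\right)^s,\qquad\text{where }\Delta=|\phi(a)-\phi(b)|\le1.
\end{equation}
Assume that $\Delta>0$. A subarc occupying a fraction $t$ of the edge $\{x,y\}$ has length $t\,d(x,y)^s\ge(t\,d(x,y))^s$. So \eqref{eq:hang2} holds if $[a,b]$ meets some edge in a subarc whose image has length at least $\Delta/4$.

Suppose that this does not happen. Take $z\in[a,b]$ with $|\phi(z)-\phi(a)|=\Delta/2$. The part of $[a,b]$ in an edge through $z$ contains neither $a$ nor $b$. It therefore contains a vertex $x\in A\cap(a,b)$, and $x$ is at distance greater than $\Delta/4$ from both $\phi(a)$ and $\phi(b)$. Choose $j$ with $\lambda r_j\le\Delta/4<\lambda^2r_j$, and let $Q\in\Q_j$ contain $x$. The subtree spanned by $Q$, together with its pendant edges, is mapped into the convex hull of $Q$. By \eqref{eq:cells} it avoids $a$ and $b$, so it lies in $T(a,b)$. Its length is at least $m(Q)\ge r_j^s$, and \eqref{eq:hang2} follows.

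Proposition \ref{prop:tree}, applied to $\phi/(4\lambda^2)$, now gives $\ell_s(A)\lesssim|T|$.
\end{proof}

\section{Finite sets with marked points}\label{sec:marks}

We now give a more flexible version of Proposition \ref{prop:finite}. A set $K_\delta(x,r)$ is allowed to have small mass if it contains a marked point, and each marked point is charged only $\delta^s$, however many scales $r$ it serves.

\begin{proposition}\label{prop:marks}
Let $A$ be a finite metric space of diameter at most $1$, and let $m$ be a finite measure on $A$. Let $W_\delta\subset A$ for $\delta\in\D$, and let $e:A\times\D\to[0,\infty)$. Suppose that for all $x\in A$ and all $\delta\le r$ in $\D$,
\begin{enumerate}
\item $m(\overline{B}(x,r))\ge r^s$;
\item if $m(K_\delta(x,r))<r^s$ and $K_\delta(x,r)\cap W_\delta=\emptyset$, then $\delta\le e(x,r)r$.
\end{enumerate}
Then
\[
\ell_s(A)\lesssim m(A)+\sum_{\delta\in\D}\delta^s\card W_\delta+\sum_{r\in\D}\int_Ae(x,r)^s\,dm(x).
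\]
\end{proposition}

We keep these hypotheses throughout the section. First we remove the function $e$ by marking more points.

\begin{lemma}\label{lem:more}
There are sets $W'_\delta\subset A$, $\delta\in\D$, with
\[
\sum_{\delta\in\D}\delta^s\card W_\delta'\le\sum_{\delta\in\D}\delta^s\card W_\delta+2^{s+1}\sum_{r\in\D}\int_Ae(x,r)^s\,dm(x)
\]
and the following property. If $r\in\D$ and $m(K_\delta(x,r))<(r/2)^s$, then $r\ge2\delta$ and $K_\delta(x,r)$ meets $W'_\delta$.
\end{lemma}

\begin{proof}
Fix $\delta$. Let $R(x)$ be the least $r\in\D$ with $m(K_\delta(x,r))<(r/2)^s$, if there is one. By (1), every such $r$ is at least $2\delta$. Consider the points $x$ for which $R(x)$ is defined and $K_\delta(x,R(x))$ misses $W_\delta$, in order of increasing $R(x)$. Select $x$ if $K_\delta(x,R(x)/2)$ is disjoint from the corresponding sets of the points already selected. Let $S_\delta$ be the set of selected points, and let $W'_\delta=W_\delta\cup S_\delta$. If $x$ is considered and not selected, then a selected point lies within $\rho_\delta$-distance $R(x)$ of $x$. This proves the last assertion.

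Let $x\in S_\delta$ and $r=R(x)/2\ge\delta$. By minimality, $m(K_\delta(x,r))\ge(r/2)^s$. For each $y\in K_\delta(x,r)$, the set $K_\delta(y,r)\subset K_\delta(x,2r)$ has mass less than $r^s$ and misses $W_\delta$. Thus $\delta\le e(y,r)r$ by (2). Since the sets $K_\delta(x,R(x)/2)$, $x\in S_\delta$, are disjoint,
\[
\delta^s\card S_\delta\le2^s\sum_{r\in\D}\left(\frac{\delta}{r}\right)^sm(\{y:\delta\le e(y,r)r\}).
\]
Summing the geometric series in $\delta$ gives the estimate.
\end{proof}

Set $\theta=64^{-s}$ and $L_\delta(r)=\{x\in A:m(K_\delta(x,r))<\theta r^s\}$.

\begin{lemma}\label{lem:count}
For each $\delta\in\D$, we have $\sum_{r\in\D}r^{-s}m(L_\delta(r))\le7\theta\card W'_\delta$.
\end{lemma}

\begin{proof}
First consider the pairs $(x,r)$ with $x\in L_\delta(r)$ for which $K_\delta(x,r)$ is a whole $\delta$-component $Z$. Every such $Z$ meets $W_\delta'$, and its total contribution to the sum is at most
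\[
\sum_{r\in\D:\ \theta r^s>m(Z)}r^{-s}m(Z)\le2\theta.
\]

For the other pairs, choose sets $N_1\subset N_{1/2}\subset N_{1/4}\subset\cdots$ such that $N_t$ is a maximal subset of $W'_\delta$ with mutual $\rho_\delta$-distances greater than $t$. Let $x\in L_\delta(r)$, and suppose that $K_\delta(x,r)$ is not a $\delta$-component. Lemma \ref{lem:more} applies to $K_\delta(x,r/32)$, so $\delta\le r/64$. Following a $\delta$-chain from $x$ that leaves $K_\delta(x,r)$, we find $y$ with
\[
r/4\le\rho_\delta(x,y)\le r/4+\delta.
\]
The lemma also applies to $K_\delta(y,r/32)\subset K_\delta(x,r)$. Hence there are points of $N_{r/32}$ within $\rho_\delta$-distance $r/16$ of $x$ and of $y$. These two points are distinct, and their $\rho_\delta$-distance is less than $r$. So one of them, say $w$, belongs to $N_{r/32}\setminus N_r$. We have $x\in K_\delta(w,r/2)\subset K_\delta(x,r)$, and in particular $m(K_\delta(w,r/2))<\theta r^s$.

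Therefore, for a fixed $r$, the points $x$ of this second kind have total mass at most $\theta r^s\card(N_{r/32}\setminus N_r)$. Each point of $W'_\delta$ belongs to $N_{r/32}\setminus N_r$ for at most five values of $r$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:marks}]
Let $\delta(x,r)$ be the least $\delta\ge0$ with $m(K_\delta(x,r))\ge\theta r^s$. It exists because $A$ is finite, and it is at most $r$ by (1). If it is positive, then the number $\delta\in\D$ with $\delta<\delta(x,r)\le2\delta$ satisfies $x\in L_\delta(r)$. By Lemma \ref{lem:count},
\[
\sum_{r\in\D}\int_A\left(\frac{\delta(x,r)}{r}\right)^sdm(x)\le2^s\sum_{\delta\in\D}\delta^s\sum_{r\in\D}r^{-s}m(L_\delta(r))\lesssim\sum_{\delta\in\D}\delta^s\card W'_\delta.
\]
Now apply Proposition \ref{prop:finite} to the measure $m/\theta$, and use Lemma \ref{lem:more}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:quant}}\label{sec:proof}

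It remains to transfer heavy chains to a finite set $A\subset X$. Let $\pi:X\to A$ send each point to a nearest point of $A$, with ties broken by a fixed order on $A$. The map $\pi$ is Borel, and
\begin{equation}\label{eq:proj}
d(\pi(y),x)\le2d(y,x)\qquad\text{for all $x\in A$ and }y\in X.
\end{equation}

\begin{lemma}\label{lem:proj}
Let $\mu$ be finite, let $c>0$, and let $A\subset X$ be finite and nonempty. There are sets $Y_\delta\subset A$, $\delta\in\D$, with
\[
\sum_{\delta\in\D}\delta^s\card Y_\delta\le\mu(X)/c
\]
and the following property. If $x\in A$, $r\ge\delta$, and $z\in C_c(x,r,\delta)$, then there is a $12\delta$-chain in $A\cap B(x,6r)$ from $x$ to a point of $Y_\delta\cup\{\pi(z)\}$.
\end{lemma}

\begin{proof}
Among the $\delta$-heavy points $y$ with $4\delta\le\dist(y,A)<5\delta$, choose a maximal set $S_\delta$ with mutual distances at least $2\delta$. Let $Y_\delta=\pi(S_\delta)$. The balls $B(y,\delta)$, $y\in S_\delta$, are disjoint, have measure greater than $c\delta^s$, and lie in $\{3\delta<\dist(\cdot,A)<6\delta\}$. These regions are disjoint for distinct $\delta\in\D$, which gives the estimate.

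Let $x=y_0,\dots,y_n$ be a heavy $\delta$-chain in $B(x,r)$ with $z\in B(y_n,\delta)$. If $\dist(y_i,A)<4\delta$ for all $i$, then $\pi(y_0),\dots,\pi(y_n),\pi(z)$ is a $10\delta$-chain. Otherwise let $i\ge1$ be the first index with $\dist(y_i,A)\ge4\delta$. Then $\dist(y_i,A)<5\delta$, so there is $y\in S_\delta$ with $d(y,y_i)<2\delta$. In this case $\pi(y_0),\dots,\pi(y_{i-1}),\pi(y)$ is a $12\delta$-chain. By \eqref{eq:proj}, both chains lie in $B(x,6r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Restricting $\mu$ to $U$ does not affect the hypotheses. After rescaling, we may therefore assume that $R=c=1$ and $\mu(X)=\mu(U)<\infty$. Let $A\subset F$ be finite and nonempty. We apply Proposition \ref{prop:marks} with
\[
m=32^s\pi_\#\mu,\qquad W_\delta=Y_{\delta/16},\qquad e(x,r)=\inf\{g_1(x,t):r/32\le t\le r/16\}.
\]
By \eqref{eq:proj}, $m(\overline{B}(x,r))\ge32^s\mu(B(x,r/2))\ge r^s$, which is hypothesis (1).

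For hypothesis (2), let $\delta\le r$ be in $\D$, and suppose that $K_\delta(x,r)$ has mass less than $r^s$ and misses $W_\delta$. By (1), $\delta\le r/2$. Apply Lemma \ref{lem:proj} with $r/16$ and $\delta/16$. The chains that it provides are $\delta$-chains of diameter at most $r$, so they cannot end in $W_\delta$. Hence $\pi$ maps $C_1(x,r/16,\delta/16)$ into $K_\delta(x,r)$. For $t\in[r/32,r/16]$ we have $\delta/16\le t$ and
\[
\mu(C_1(x,t,\delta/16))\le\mu(C_1(x,r/16,\delta/16))<(r/32)^s\le t^s.
\]
Thus $g_1(x,t)\ge\delta/(16t)\ge\delta/r$, which is (2).

Finally, $\sum_\delta\delta^s\card W_\delta\le16^s\mu(X)$, and $\sum_re(x,r)^s\le M/\log2$ for every $x\in A$. We conclude that $\ell_s(A)\lesssim(1+M)\mu(X)$, and Lemma \ref{lem:finite} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:gap}, $\mathcal{R}$ is Borel and is the union over $n\in\N$ of the sets
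\[
F_n=\left\{x:\ J_{1/n}(x)\le n,\ \ \mu(B(x,3/n))<\infty,\ \ \mu(B(x,r))\ge r^s/n\text{ for }0<r\le1/n\right\}.
\]
Divide $F_n$ into countably many sets of diameter at most $1/n$. By Theorem \ref{thm:quant}, each of them has finite H\"older length, and so lies in a fragment.

Conversely, every fragment $\G$ is of the form considered in Proposition \ref{prop:nec} for some $L\ge1$. For each $c>0$, the function $J_c$ is finite almost everywhere on $\G_c$, so $\mu(\G\setminus\mathcal{R})\le8cL$. Now let $c\to0$.
\end{proof}

\section{Measures with connected tangents}\label{sec:conn}

We deduce Theorem \ref{thm:conn} from the following statement, which holds in any $X$. It asks for chains at only one relative resolution.

\begin{proposition}\label{prop:conn}
Let $\mu$ be finite, let $c>0$ and $M\ge1$, and let $F\subset X$ have diameter at most $R$. Suppose that whenever $0<r\le R$ and $x,y\in F$ satisfy $d(x,y)\le r$, there is a heavy $(r/32)$-chain from $x$ to $y$ in $B(x,Mr)$. Then $\ell_s(F)<\infty$.
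\end{proposition}

\begin{proof}
We may assume that $R=1$ and that $M$ is a power of $2$. Let $A\subset F$ be finite and nonempty. With the sets of Lemma \ref{lem:proj}, put
\[
W_\delta=\bigcup\{Y_t:t\in\D,\ t\ge\delta/32\}.
\]
Then $\sum_\delta\delta^s\card W_\delta\lesssim\sum_tt^s\card Y_t\le\mu(X)/c$.

Fix $\delta\in\D$. We claim that if $r\in\D$ and $x,y\in A$ satisfy $d(x,y)\le r$, then there is a $\delta$-chain in $A\cap B(x,12Mr)$ from $x$ to a point of $W_\delta\cup\{y\}$. This is trivial for $r\le\delta$. Let $r>\delta$, and assume the claim for $r/2$. Since $y\in C_c(x,Mr,r/32)$, Lemma \ref{lem:proj} gives an $(r/2)$-chain in $A\cap B(x,6Mr)$ from $x$ to $W_\delta\cup\{y\}$. Apply the claim for $r/2$ to its steps in turn, and stop if a point of $W_\delta$ is reached. This proves the claim for $r$.

Consequently, for each $r\in\D$ the set $K_\delta(x,r)$ either meets $W_\delta$ or contains $A\cap\overline{B}(x,r/32M)$. The hypothesis with $y=x$ shows that every point of $F$ is $t$-heavy for all $t\le1/32$. By \eqref{eq:proj}, the measure $m=c^{-1}(64M)^s\pi_\#\mu$ satisfies $m(\overline{B}(x,r/32M))\ge r^s$. So Proposition \ref{prop:marks} applies with $e=0$, and gives $\ell_s(A)\lesssim M^s\mu(X)/c$. We finish by Lemma \ref{lem:finite}.
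\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Let $E_n$ be the set of $x\in E$ such that $\mu(B(x,r))\ge r^s/n$ and $\mu(B(x,2r))\le n\mu(B(x,r))$ for all $r\le1/n$. Then $E=\bigcup_nE_n$. Fix $x\in E_n$. We claim that there is an integer $M\ge n$ with the following property. If $r\le1/M$ and $y\in E_n\cap\overline{B}(x,r)$, then there is a heavy $(r/32)$-chain, with constant $c=1/M$, from $x$ to $y$ in $B(x,Mr)$.

Suppose that this fails for every $M$, at a scale $r_M$ and a point $y_M$. By the doubling condition at $x$, along a subsequence the measures $\mu_{x,r_M}/\mu(B(x,r_M))$ converge to a tangent measure $\nu$. We may also assume that $(y_M-x)/r_M\to y$. For every $k\ge0$,
\[
\mu(B(x,r_M))\le\mu(B(y_M,2r_M))\le n^k\mu(B(y_M,2^{1-k}r_M)).
\]
Hence $y\in\spt\nu$, and similarly $0\in\spt\nu$. Since $\spt\nu$ is connected, it contains points $0=z_0,\dots,z_l=y$ with consecutive distances less than $1/64$. Choose $\eta>0$ with $\nu(B(z_i,1/64))>\eta$ for all $i$. For large $M$ in the subsequence, consider the points
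\[
x+r_Mz_0,\ \dots,\ x+r_Mz_l,\ y_M.
\]
They lie in $B(x,Mr_M)$, and consecutive ones are less than $r_M/32$ apart. The balls of radius $r_M/32$ about them have measure at least $\eta r_M^s/n$, which exceeds $(r_M/32)^s/M$ for large $M$. This contradiction proves the claim.

Divide $E_n$ according to the value of $M$, and then into countably many sets $F$ of diameter at most $1/M$. Proposition \ref{prop:conn} applies to each $F$, once $\mu$ is restricted to a sufficiently large ball.
\end{proof}

The next proof adapts Besicovitch's argument with pairs of balls \cite{Bes}.

\begin{proof}[Proof of Corollary \ref{cor:bes}]
Let $\mu=\Hs|_E$. By \cite[Theorem 2.3]{Falconer}, for $\mu$-a.e.\ $x$ the upper limit of $\mu(U)/(\diam U)^s$, over convex sets $U\ni x$ with $\diam U\to0$, equals $1$. Taking convex hulls does not change diameters. Hence $\mu$ is carried by countably many closed sets $F$ of the following form. There are constants $r_0,\sigma,\tau>0$ with $2^{s+1}\sigma>3^s\tau$, and $F$ consists of the points $x$ such that
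\begin{equation}\label{eq:bes}
\mu(\overline{B}(x,r))\ge\sigma(2r)^s\qquad\text{and}\qquad\mu(U)\le\tau(\diam U)^s
\end{equation}
for all $r<r_0$ and all open $U\ni x$ of diameter less than $r_0$. By Theorem \ref{thm:conn}, it suffices to show that at each $\mu$-density point $x\in F$, every tangent measure $\nu$ has connected support.

By \eqref{eq:bes}, after multiplying $\nu$ by a constant we have $\nu=\lim r_i^{-s}\mu_{x,r_i}$. Since $x$ is a density point, each point of $\spt\nu$ is a limit of points of $r_i^{-1}(F-x)$. So $\nu$ satisfies \eqref{eq:bes} at every point of its support and at every scale.

Suppose that $\spt\nu$ is the union of disjoint nonempty closed sets $S_1,S_2$. Choose $\eta<1$ with $2^{s+1}\eta^s\sigma>3^s\tau$. There are $y_1\in S_1$ and $y_2\in S_2$ such that, with $r=|y_1-y_2|$, the set $\overline{B}(y_1,\eta r)\cap\overline{B}(y_2,\eta r)$ misses $\spt\nu$. Indeed, otherwise we could repeatedly replace one point of a pair by a point of that intersection, and the pairs would converge to a point of $S_1\cap S_2$. For such a pair,
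\[
2\sigma(2\eta r)^s\le\nu\left(B(y_1,r)\cup B(y_2,r)\right)\le\tau(3r)^s,
\]
which contradicts the choice of $\eta$.
\end{proof}

\section{Two sets with the same tangents}\label{sec:ex}

In this section we prove Theorem \ref{thm:ex}. Fix an integer $b$ so large that $\lambda:=(2b)^{1/s}$ satisfies $4\le\lambda\le b/2$, and an integer $P$ with $2^P\ge8\pi b$. Both are chosen to depend only on $s$. Let $S=\{n_1<n_2<\cdots\}$ be a set of positive multiples of $P$ with $n_{i+1}-n_i\to\infty$. Define $q_0=1$, and for $k\ge1$ let
\[
q_k=\begin{cases}b\,q_{k-1},&\text{if }k\in S,\\2b\,q_{k-1},&\text{if }k\notin S.\end{cases}
\]
Let $e_k$ be the standard basis of $\mathbb{C}^P$, with indices read modulo $P$. Define $\Phi:\R/\Z\times\{0,1\}^S\to\mathbb{C}^P\times\R$ by
\[
\Phi(t,\omega)=(W(t),V(\omega)):=\Big(\sum_{k\ge0}\lambda^{-k}e^{2\pi iq_kt}e_k,\ \sum_{k\in S}\lambda^{-k}\omega_k\Big).
\]
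The device of cycling through the coordinates is taken from Assouad's embedding theorem \cite{Assouad}. Let $E_S$ be the image of $\Phi$. Let $\mu_S$ be the image of the product of Lebesgue measure and the fair coin-tossing measure.

\subsection{Gap numbers of $\mu_S$}

Suppose that the distance from $t$ to $t'$ in $\R/\Z$ lies in $(\frac1{2q_{k+1}},\frac1{2q_k}]$. The $j$-th term of $W(t)-W(t')$ has norm at most $\pi2^{-|j-k|}\lambda^{-k}$, and the $k$-th term has norm at least $\lambda^{-k}/b$. The other terms in the direction $e_k$ add up to at most $4\pi2^{-P}\lambda^{-k}$. Hence
\begin{equation}\label{eq:W}
\tfrac1{2b}\lambda^{-k}\le|W(t)-W(t')|\le3\pi\lambda^{-k}.
\end{equation}
If $\omega$ and $\omega'$ first differ at the index $k$, then
\begin{equation}\label{eq:V}
\tfrac12\lambda^{-k}\le|V(\omega)-V(\omega')|\le2\lambda^{-k}.
\end{equation}
In particular $\Phi$ is injective. For $x=\Phi(t,\omega)$ and $0\le j\le k$, let $Q_{j,k}(x)$ be the set of points $\Phi(t',\omega')$ with $|t-t'|\le1/(2q_j)$ and $\omega'_n=\omega_n$ for all $n\le k$. Negative indices are read as $0$. Writing $N(j,k)=\card(S\cap(j,k])$, we have
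\begin{equation}\label{eq:box}
\mu_S(Q_{j,k}(x))=q_j^{-1}2^{-N(0,k)}=\lambda^{-sj}2^{-N(j,k)}.
\end{equation}
By \eqref{eq:W} and \eqref{eq:V}, there is an integer $a$, depending only on $s$, such that
\begin{equation}\label{eq:balls}
Q_{j+a,j+a}(x)\subset B(x,\lambda^{-j-1})\qquad\text{and}\qquad E_S\cap B(x,3\lambda^{-j})\subset Q_{j-a,j-a}(x).
\end{equation}
Thus $\mu_S$ is Ahlfors $s$-regular, and so it is comparable to $\Hs|_{E_S}$.

\begin{lemma}\label{lem:exgap}
Let $x\in E_S$ and $0<\delta\le r\le1$, with $\lambda^{-j-1}<r\le\lambda^{-j}$ and $\lambda^{-k-1}<\delta\le\lambda^{-k}$. For every $c>0$,
\[
\mu_S(C_c(x,r,\delta))\lesssim2^{-N(j,k)}r^s.
\]
If $c$ is small enough in terms of $s$, then also $2^{-N(j,k)}r^s\lesssim\mu_S(C_c(x,r,\delta))$.
\end{lemma}

\begin{proof}
Every $\delta$-heavy point lies within $\delta$ of $E_S$. So each point of $E_S\cap C_c(x,r,\delta)$ lies in $B(x,2r)$ and is joined to $x$ by a chain in $E_S$ with steps less than $3\delta$. By \eqref{eq:balls}, it belongs to $Q_{j-a,k-a}(x)$.

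If $c$ is small, then every point of $E_S$ is $\delta$-heavy. Write $x=\Phi(t,\omega)$. The points $\Phi(t',\omega)$ with $|t-t'|\le1/(2q_{j+a})$ form a connected subset of $E_S\cap B(x,r)$ containing $x$. Its open $\delta$-neighborhood lies in the cluster and contains $Q_{j+a,k+a}(x)$. Both estimates now follow from \eqref{eq:box}.
\end{proof}

\subsection{Tangents of $E_S$}

\begin{lemma}\label{lem:extan}
There is a family $\mathcal{T}$ of closed sets with at most two components, independent of $S$, such that $\tang(E_S,x)=\mathcal{T}$ for $\mu_S$-a.e.\ $x$. The family of tangent measures of $\mu_S$ is also almost everywhere constant and independent of $S$.
\end{lemma}

\begin{proof}
Write $x=\Phi(t,\omega)$ and $t=\sum_{k\ge1}a_k/q_k$, with integer digits $0\le a_k<q_k/q_{k-1}$. We code $x$ by a sequence of letters. The $k$-th letter is the \emph{ordinary} letter $a_k$ if $k\notin S$, and the \emph{special} letter $(a_k,\omega_k)$ if $k\in S$. With respect to $\mu_S$, the letters are independent, and each is uniformly distributed among the $2b$ letters of its kind.

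Let $\Xi$ be the set of sequences of letters indexed by $\Z$ that have at most one special letter, placed at a multiple of $P$. For $\xi\in\Xi$, let $S(\xi)$ be the set of its special indices. Define $q_k(\xi)$ for all $k\in\Z$ by $q_0(\xi)=1$ and the same recursion as before. Using the digits of $\xi$, set $\theta_k=\sum_{j>k}a_jq_k(\xi)/q_j(\xi)$ and
\[
\Psi_\xi(u,\omega')=\Big(\sum_{k\in\Z}\lambda^{-k}e^{2\pi i\theta_k}\big(e^{2\pi iq_k(\xi)u}-1\big)e_k,\ \sum_{k\in S(\xi)}\lambda^{-k}(\omega'_k-\omega_k)\Big)
\]
for $u\in\R$ and $\omega'\in\{0,1\}^{S(\xi)}$. The $k$-th term of the first series has norm at most $2\pi(1+|u|)2^{-|k|}$. The proof of \eqref{eq:W} applies to this series for all $k\in\Z$, so $\Psi_\xi$ is proper. Its image $T_\xi$ is closed and has at most two components. Let $\nu_\xi$ be the image under $\Psi_\xi$ of the product of Lebesgue measure and counting measure.

Let $k_n\to\infty$ be multiples of $P$, and suppose that the code of $x$, shifted by $k_n$, converges letter by letter to $\xi\in\Xi$. We claim that $\lambda^{k_n}(E_S-x)\to T_\xi$. This set is parameterized by
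\[
(u,\omega')\mapsto\lambda^{k_n}\left(\Phi(t+u/q_{k_n},\omega')-\Phi(t,\omega)\right),\qquad|u|\le q_{k_n}/2,
\]
which is given by the formula for $\Psi$ applied to the shifted code, with sums over $k\ge-k_n$. By \eqref{eq:W} and \eqref{eq:V}, for each $R$ there is a constant $C_R$ such that all points in $\overline{B}(0,R)$ have $|u|\le C_R$ and $\omega'_k=\omega_k$ at the shifted indices $k<-C_R$. On this range of parameters the series are dominated by a fixed geometric series, and each term converges uniformly to the corresponding term of $\Psi_\xi$. This proves the claim. In these coordinates, $\lambda^{sk_n}\mu_S$ is the product of Lebesgue measure in $u$, counting measure in $\omega'_k$ for shifted indices $k\le0$, and fair coins for $k>0$. Hence the rescaled measures converge weakly to $\nu_\xi$ or to $\frac12\nu_\xi$.

Given $r_n\to0$, choose multiples $k_n$ of $P$ with $1\le\lambda^{k_n}r_n\le\lambda^P$. Along a subsequence, both $\lambda^{k_n}r_n$ and the shifted codes converge. The limit code belongs to $\Xi$, because $n_{i+1}-n_i\to\infty$. So every tangent at $x$ is a dilation of some $T_\xi$, and every tangent measure is a multiple of a dilation of some $\nu_\xi$.

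Conversely, fix a word $\xi_{-l}\cdots\xi_l$ with $\xi\in\Xi$. There are infinitely many disjoint windows $[k-l,k+l]$, with $k$ a multiple of $P$, in which the elements of $S$ are exactly the positions of the special letters of the word. By independence and the Borel--Cantelli lemma, the code of almost every $x$ shows the word in infinitely many of these windows. There are countably many words, so for almost every $x$ every $\xi\in\Xi$ occurs as a limit. Thus we may take $\mathcal{T}$ to be the family of all dilations of the sets $T_\xi$, and the tangent measures are exactly the positive multiples of the dilations of the measures $\nu_\xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ex}}

Define $S_1$ and $S_2$ by $n_1=P$ and, respectively,
\[
n_{i+1}-n_i=Pi\qquad\text{and}\qquad n_{i+1}-n_i=P\lceil\log\log(i+2)\rceil.
\]
Let $E_1=E_{S_1}$ and $E_2=E_{S_2}$. Lemma \ref{lem:extan} gives the assertions about tangents and tangent measures.

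Consider $S_1$, and fix a small $c$. By Lemma \ref{lem:exgap}, the inequality $\mu_{S_1}(C_c(x,r,\delta))\le cr^s$ forces $N(j,k)\ge2$. If $n_{i-1}\le j<n_i$, where $n_0=0$, this means that $k\ge n_{i+1}$. So $g_c(x,r)\le\lambda^{j+1-n_{i+1}}$ for $r\in(\lambda^{-j-1},\lambda^{-j}]$, and
\[
\sup_{x\in E_1}J_c(x)\lesssim\sum_i\lambda^{-s(n_{i+1}-n_i)}<\infty.
\]
By Theorem \ref{thm:quant}, each subset of $E_1$ of diameter at most $1$ lies in a $(1/s)$-H\"older curve. Joining finitely many of these curves by segments, we obtain (2).

Now consider $S_2$, and let $c>0$ be arbitrary. By Lemma \ref{lem:exgap}, there is an integer $l\ge1$ such that $\mu_{S_2}(C_c(x,r,\delta))\le cr^s$ whenever $N(j,k)\ge l$. Taking $j=n_i$, $k=n_{i+l}$, and $\delta=\lambda^{-k}$, we find that for every $x\in E_2$,
\[
J_c(x)\ge\log\lambda\sum_i\lambda^{-s(n_{i+l}-n_i)}.
\]
The $i$-th term is bounded below by a constant times a negative power of $\log(i+l+2)$, so the series diverges. Hence $E_2\cap\mathcal{R}=\emptyset$, and (3) follows from Theorem \ref{thm:main}.\qed

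\end{document}
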